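\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Mp{\mathcal M_p}
\def\LL{\mathcal L}
\def\UU{\mathfrak U}
\def\eps{\varepsilon}
\def\half{\frac12}
\def\Top{\mathrm{Top}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{im}

\title[Riesz transforms on differential forms]{Riesz transforms on differential forms of periodic manifolds and nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a Riemannian covering of a closed manifold $N$ with deck group $\Z^D$, and let $\Delta_k$ be the Hodge-de Rham Laplacian on $k$-forms. We give a necessary and sufficient condition for the Riesz transforms $d(\Delta_k+\eps)^{-\half}$ to be bounded on $L^p$ uniformly in $\eps>0$. We do the same for $\sqrt t\,de^{-t\Delta_k}$ and $e^{-t\Delta_k}$. Each of these bounds holds either for all $p\in(1,\infty)$ or only for $p=2$. The condition is expressed by the twisted homology of $N$, and so it does not depend on the metric. It holds in every degree if $N$ is homotopy equivalent to a compact K\"ahler manifold.

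We also exhibit a $\Z^2$-covering and a nilpotent Lie group of dimension $7$ on which the Riesz transform $d\Delta_1^{-\half}$ is unbounded on $L^p$ for every $p\ne2$. The obstruction comes from Besicovitch sets.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete non-compact Riemannian manifold and denote by $\Delta_k=dd^*+d^*d$ the Hodge-de Rham Laplacian on $k$-forms. The Riesz transform $d\Delta_k^{-\half}$, understood as the strong limit of $d(\Delta_k+\eps)^{-\half}$ as $\eps\to0$, is a contraction on $L^2$. The study of such operators on $L^p$, $1<p<\infty$, goes back to Strichartz \cite{St}. We shall consider the three estimates
\begin{align}
&\sup_{\eps>0}\|d(\Delta_k+\eps)^{-\half}\|_{p\to p}<\infty,\label{R}\\
&\sup_{t>0}\sqrt t\,\|de^{-t\Delta_k}\|_{p\to p}<\infty,\label{G}\\
&\sup_{t>0}\|e^{-t\Delta_k}\|_{p\to p}<\infty.\label{H}
\end{align}
By Fatou's lemma, \eqref{R} implies that $d\Delta_k^{-\half}$ is bounded on $L^p$. For $k=0$ the converse is true, and \eqref{H} is automatic.

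Much is known for functions. Coulhon and Duong \cite{CD} treated $1<p\le2$ under volume doubling and a Gaussian upper bound for the heat kernel. R.~Chen, Jiang, Li and Li \cite{CJLL} have recently removed both assumptions. For $p>2$, Auscher, Coulhon, Duong and Hofmann \cite{ACDH} proved under Li-Yau estimates that \eqref{R} and \eqref{G} are equivalent up to the endpoint. All exponents are admissible on Lie groups of polynomial growth, by Alexopoulos \cite{A}, and on coverings of polynomial growth of closed manifolds, by Dungey \cite{Du}.

On forms, the general $L^p$ results rest on curvature or on kernel bounds for $e^{-t\Delta_k}$. Bakry \cite{B} assumed that the Weitzenb\"ock terms are non-negative. Auscher, McIntosh and Russ \cite{AMR} showed that under doubling alone the Riesz transform and the semigroup are bounded on Hardy spaces of forms. This leaves the problem of comparing these spaces with $L^p$. Magniez \cite{M} and P.~Chen, Magniez and Ouhabaz \cite{CMO} considered $1$-forms under doubling, a Gaussian upper bound on functions, and subcriticality of the negative part of the Ricci curvature. They obtained $L^p$ bounds on an interval $(p_0',2]$, and in \cite{CMO} the Hardy space is identified with $L^p$ on this interval. Precise results are available for asymptotically conic manifolds (Guillarmou and Sher \cite{GSh}) and for Heisenberg groups (M\"uller, Peloso and Ricci \cite{MPR}).

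We ask what happens on forms in the settings of \cite{A} and \cite{Du}. Let $M$ be a connected Riemannian covering of a closed manifold $N$ with deck group $\Z^D$. Doubling and Gaussian bounds on functions hold. The subcritical condition, however, gives $(\Delta_1\omega,\omega)\ge c\|\nabla\omega\|_2^2$, and thus forces every harmonic $1$-form on $N$ to be parallel. We prove that the answer is in fact topological.

For a polynomial curve $\Gamma$ in $\R^D$, let $\Lambda_\Gamma$ be the ring $\C[[z]]$, on which $\gamma\in\Z^D$ acts by multiplication by $e^{i\gamma\cdot\Gamma(z)}$. The homology $H_k(N;\Lambda_\Gamma)$ with these local coefficients is a finitely generated $\C[[z]]$-module. We use the curves
\begin{equation}\label{curve}
\Gamma(z)=\xi_0+a_1z^{w_1}v_1+\dots+a_Dz^{w_D}v_D,
\end{equation}
where $\xi_0\in\R^D$, $(v_i)$ is a basis of $\R^D$, and $0<w_1<\dots<w_D$ are integers. Our condition is the following.
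\begin{quote}
$(\Top_k)$ For every choice of $\xi_0$, $(v_i)$ and $(w_i)$, the isomorphism class of the torsion submodule of $H_k(N;\Lambda_\Gamma)$ is the same for all $a\in(\R\setminus\{0\})^D$.
\end{quote}
Our main result, Theorem \ref{main}, states that for any given $p\ne2$, each of \eqref{R} and \eqref{G} is equivalent to $(\Top_k)$. It also states that \eqref{H} is equivalent to $(\Top_{k-1})$ and $(\Top_k)$ together. Hence one exponent $p\neq2$ gives all exponents, and one periodic metric gives all periodic metrics. For $k=1$ only the homomorphism $\pi_1(N)\to\Z^D$ matters.

In Section \ref{sec:kahler} we verify the condition in all degrees when $N$ has the homotopy type of a compact K\"ahler manifold. All Riesz transforms and Hodge projections on $M$ are then bounded on $L^p$ for $1<p<\infty$.

In the last section we give two manifolds on which $d\Delta_1^{-\half}$ is unbounded for every $p\ne2$. One is a $\Z^2$-covering and the other is a two-step nilpotent Lie group. So the theorems of Alexopoulos and Dungey do not extend to $1$-forms, even for $p$ close to $2$. Also, the $L^p$ theory of \cite{MPR} does not extend to all nilpotent groups. We do not obtain a characterization for nilpotent groups. We also point out that the uniformity in $\eps$ cannot be dropped from our characterization, see Remark \ref{square}.

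Some of our tools have well-known sources. The use of Besicovitch sets for multipliers is due to Fefferman \cite{F}. Kenig and Tomas \cite{KT} applied it to the smooth symbol $(\xi_2-\xi_1^2+i)^{-1}$. The homotopy invariance of the $L^2$ spectrum near zero is due to Gromov and Shubin \cite{GS}, and Lott \cite{L} studied it on abelian coverings by Floquet theory. The K\"ahler case relies on a linearization theorem of Green and Lazarsfeld \cite{GL}. The main new step is Theorem \ref{matrix}: for an analytic family of non-negative matrices, either the Marcinkiewicz theorem applies or there is a Besicovitch obstruction.

In what follows $1<p<\infty$. The letters $c$ and $C$ stand for positive constants whose values may vary, and $f\asymp g$ means $cg\le f\le Cg$.

\section{Preliminaries on Fourier multipliers}

We denote by $\Mp$ the Banach algebra of Fourier multipliers of $L^p(\R^D)$. A matrix belongs to $\Mp$ if its entries do. The norm is unchanged by complex conjugation, by invertible affine changes of variables, and by replacing $p$ with $p'$. It is lower semicontinuous under bounded a.e.\ convergence. A family $(m_t)$ is said to be \emph{bounded in $\Mp$ near $\xi_0$} if $\sup_t\|\chi m_t\|_{\Mp}<\infty$ for some $\chi\in C_c^\infty$ which equals $1$ near $\xi_0$.

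Let $\LL$ be a finite set of non-zero linear forms spanning the dual of $\R^D$. We call $\xi\in\R^D$ \emph{regular} if no $\ell\in\LL$ vanishes at $\xi$, and we then put
$$|\zeta|_\xi=\max_{\ell\in\LL}\frac{|\ell(\zeta)|}{|\ell(\xi)|},\qquad\zeta\in\C^D.$$

\begin{lemma}\label{marc}
Let $(m_t)$ be a family of functions defined at the regular points near $0$. Assume that around each such point $\xi$, every $m_t$ extends holomorphically to $\{\xi+\zeta:|\zeta|_\xi<c\}$ and is bounded there by $C$, where $c$ and $C$ do not depend on $t$ and $\xi$. Then $(m_t)$ is bounded in $\Mp$ near $0$.
\end{lemma}

\begin{proof}
Cauchy's estimates give
\begin{equation}\label{symbol}
|\partial_{v_1}\cdots\partial_{v_r}m_t(\xi)|\le C_r|v_1|_\xi\cdots|v_r|_\xi .
\end{equation}
For each basis $B\subset\LL$ let $\rho_B=\prod_{\ell\in B}\ell^{-2}$. The functions $\rho_B/\sum_{B'}\rho_{B'}$ satisfy \eqref{symbol}, and so does any $\chi\in C_c^\infty$. Taking smooth functions of these quotients, we get a partition of unity $(\psi_B)$ on the regular set which satisfies \eqref{symbol}, with $\rho_B\ge c\max_{B'}\rho_{B'}$ on the support of $\psi_B$.

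Let $B=(x_1,\dots,x_D)$ have dual basis $(v_i)$. If $\ell\in\LL$ and $\ell(v_i)\ne0$, then replacing $x_i$ by $\ell$ gives another basis. Hence $|\ell|\ge c|x_i|$ on the support of $\psi_B$, and so $|v_i|_\xi\le C/|x_i(\xi)|$ there. It follows that $\chi\psi_Bm_t$ is smooth off the hyperplanes $x_i=0$ and that $|x^\alpha\partial_x^\alpha(\chi\psi_Bm_t)|\le C_\alpha$. We apply the Marcinkiewicz multiplier theorem in the coordinates $B$, and sum over $B$.
\end{proof}

The next lemma is a version of the argument in \cite{F}.

\begin{lemma}\label{besi}
Let $p\ne2$, $D\ge2$, and let $(m_\nu)$ be a bounded sequence in $\Mp$. Let $B_\nu:\R^2\to\R^D$ be linear, let $\xi_\nu(\sigma)\in\R^D$, and let $\phi\in L^\infty(\R)$. Assume that for each $\sigma\in\R$ and a.e.\ $y\in\R^2$, the function $m_\nu$ is continuous at $\xi_\nu(\sigma)+B_\nu y$ and
$$m_\nu(\xi_\nu(\sigma)+B_\nu y)\longrightarrow\phi(y_2-\sigma y_1).$$
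Then $\phi$ is a.e.\ constant.
\end{lemma}

\begin{proof}
We may take $p>2$. By the Marcinkiewicz-Zygmund theorem, the $m_\nu$ act uniformly boundedly on $L^p(\R^D;\ell^2)$. We modulate each component separately. This gives the same bound for the diagonal multiplier with entries $m_\nu(\xi_\nu(\sigma_a)+\cdot)$, for any finite family $(\sigma_a)$. Compose it with invertible linear maps converging to $(y,y')\mapsto B_\nu y$, and then let $\nu\to\infty$. The limit does not depend on $y'\in\R^{D-2}$. Therefore the operators $\Phi_\sigma$ on $\R^2$ with symbols $\phi(y_2-\sigma y_1)$ satisfy
\begin{equation}\label{sq}
\Big\|\Big(\sum_a|\Phi_{\sigma_a}f_a|^2\Big)^{\half}\Big\|_p\le C\Big\|\Big(\sum_a|f_a|^2\Big)^{\half}\Big\|_p .
\end{equation}

Suppose that $\phi$ is not constant. Then its inverse Fourier transform $\check\phi$ is not supported at $0$. So there are disjoint compact intervals $I,J$ and $g\in C_c^\infty(I)$ such that $|\check\phi*g|\ge1$ on $J$.

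We use a standard construction (cf.\ \cite{W}). Cut $J$ into $n$ equal intervals, and number their midpoints $s_1,\dots,s_n$ by decreasing distance to $I$. For $a\in\{0,\dots,n-1\}^n$ set
$$\ell_a(s)=\sum_{i=1}^na_in^{-i}(s-s_i),\qquad S_a=\{x\in\R^2:|x_1+\ell_a(x_2)|<\delta\},$$
where $2\delta=\mathrm{dist}(I,J)\,n^{-n}$. If $s\in I$ and $i$ is the first index at which $a$ and $a'$ differ, then
$$|\ell_a(s)-\ell_{a'}(s)|\ge|s-s_i|\Big(n^{-i}-(n-1)\sum_{j=i+1}^nn^{-j}\Big)\ge2\delta.$$
Thus the strips $S_a$ are disjoint in $\R\times I$. If $s$ lies in the $i$-th piece of $J$, then all the numbers $\ell_a(s)$ are within $Cn^{-i}$ of a set of at most $n^{i-1}$ points. Thus the union of the strips meets $\R\times J$ in a set of area at most $C/n$.

Let $\sigma_a$ be the slope of $\ell_a$, and let $f_a=g(x_2)1_{S_a}$. Then $\Phi_{\sigma_a}f_a=(\check\phi*g)(x_2)1_{S_a}$, and the right-hand side of \eqref{sq} is bounded independently of $n$. By H\"older's inequality,
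$$\mathrm{dist}(I,J)\,|J|\le\int_{\R\times J}\sum_a|\Phi_{\sigma_a}f_a|^2\le Cn^{-(1-\frac2p)}.$$
This is false for large $n$.
\end{proof}

We shall also need the local form of Fefferman's theorem.

\begin{corollary}\label{feff}
Let $f$ be real and smooth near $\xi_0$. Assume that its restriction to some affine plane has a simple zero along a curve through $\xi_0$ with non-zero curvature. If $p\neq2$, then $\sgn f$ is not in $\Mp$ near $\xi_0$.
\end{corollary}

\begin{proof}
In suitable affine coordinates on the plane, the curve is the graph of $\kappa(s)=s^2/2+O(s^3)$. Apply Lemma \ref{besi} with $m_\nu=\chi\sgn f$, $\xi_\nu(\sigma)=(\sigma/\nu,\kappa(\sigma/\nu))$ and $B_\nu y=(\nu^{-2}y_1,\nu^{-3}y_2)$. The limit is $\phi=\pm\sgn$.
\end{proof}

\section{Multipliers associated with analytic families of matrices}

Let $P\not\equiv0$ be real-analytic near $\xi_0$. Given affine coordinates centred at $\xi_0$ and integers $0<w_1<\dots<w_D$, there is a non-zero polynomial $P_w$ such that
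$$P(a_1z^{w_1},\dots,a_Dz^{w_D})=z^\kappa P_w(a)+O(z^{\kappa+1}).$$

\begin{definition}
We say that $P$ is \emph{non-degenerate} at $\xi_0$ if, for all such coordinates and integers, $P_w$ has no zero in $(\R\setminus\{0\})^D$. The zero function is also called non-degenerate.
\end{definition}

Equivalently, the order of vanishing of $P$ along the curves \eqref{curve} does not depend on $a\in(\R\setminus\{0\})^D$. Products of non-degenerate functions are non-degenerate. The notion resembles non-degeneracy with respect to the Newton polyhedron. Here, however, all affine coordinates are used and the weights must be distinct.

For an $n\times n$ matrix $A$, let $e_j=e_j(A)$ be the $j$-th elementary symmetric function of its eigenvalues, with $e_0=1$. An analytic family $A(\xi)$ is called non-degenerate at $\xi_0$ if all the functions $e_j$ are.

\begin{theorem}\label{matrix}
Let $A(\xi)$ be a real-analytic family of non-negative Hermitian matrices defined near $\xi_0\in\R^D$.

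i) Assume that $A$ is non-degenerate at $\xi_0$. Let $T(\xi)$ be a real-analytic family of matrices with $T^*T\le A$. Then for every $p$ the families
$$T(A+\eps)^{-\half},\qquad\sqrt t\,Te^{-tA},\qquad e^{-tA}\qquad(\eps,t>0)$$
are bounded in $\Mp$ near $\xi_0$.

ii) Let $F$ be continuous on $[0,\infty]$, with $F(0)=0$ and $F>0$ on $(0,\infty)$. If $(\tr F(tA))_{t>0}$ is bounded in $\Mp$ near $\xi_0$ for some $p\ne2$, then $A$ is non-degenerate at $\xi_0$.
\end{theorem}

\begin{proof}
We take $\xi_0=0$. The first two steps prove i), and the last two prove ii).

\medskip
{\bf Step I}. Let $P$ be non-degenerate, and let $g$ be analytic with $|g|\le|P|$ at the real points near $0$. We show that there are $\LL$ and $C$ such that
\begin{equation}\label{box}
|g(\xi+\zeta)|\le C|P(\xi)|\quad\text{for all regular $\xi$ near $0$ and }|\zeta|_\xi\le1.
\end{equation}

We may assume $g\not\equiv0$. For a basis $x=(x_1,\dots,x_D)$ of linear forms and $C>0$, let $Y(x,C)$ be the set of real $\xi$ such that either some $x_i(\xi)$ vanishes, or $g$ is holomorphic and bounded by $C|P(\xi)|$ on the polydisc $\{|x_i|\le2|x_i(\xi)|,\ 1\le i\le D\}$. It is enough to cover a neighbourhood of $0$ by finitely many of these sets. We can then take for $\LL$ the union of the corresponding bases.

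If there is no such cover, some ultrafilter $\UU$ on $\R^D$ converges to $0$ and contains none of the sets $Y(x,C)$. In particular it contains no hyperplane through $0$. All limits in this step are taken along $\UU$.

Take any basis of linear forms, and let $x_1$ be an element of it whose modulus is the largest on a set of $\UU$. Then $\ell\mapsto\lim\ell/x_1$ is a non-zero linear functional, and we repeat the construction in its kernel. This produces coordinates $x$ with $x_1\to0$ and $x_{i+1}/x_i\to0$.

Write $P=\sum c_\alpha x^\alpha$. By Dickson's lemma, the set $\mathcal F$ of minimal elements of $\{\alpha:c_\alpha\ne0\}$ for the product order is finite. We have $P=\sum_{\alpha\in\mathcal F}x^\alpha(c_\alpha+O(|x|))$ near $0$ in $\C^D$. Choose $\alpha_0\in\mathcal F$ for which $|x^{\alpha_0}|$ is the largest on a set of $\UU$, and let $\rho_\alpha=\lim x^{\alpha-\alpha_0}$. Then
\begin{equation}\label{lim}
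x^{-\alpha_0}P(x_1u_1,\dots,x_Du_D)\longrightarrow Q(u):=\sum_{\alpha\in\mathcal F}c_\alpha\rho_\alpha u^\alpha\not\equiv0,
\end{equation}
locally uniformly in $u\in\C^D$.

We claim that $Q(1,\dots,1)\ne0$. Let $\mathcal F_0=\{\alpha\in\mathcal F:\rho_\alpha\ne0\}$, and let $Z$ be the real span of $\mathcal F_0-\alpha_0$. Decompose $(-\log|x_i|)_i=b'+b''$ with $b'\in Z$ and $b''\perp Z$. Then $b'$ has a finite limit $b$. Consequently the quantities
$$b''_1,\qquad b''_{i+1}-b''_i,\qquad b''\cdot(\alpha-\alpha_0)\quad(\alpha\in\mathcal F\setminus\mathcal F_0)$$
all tend to $+\infty$. Since $Z^\perp$ is a rational subspace, it contains an integer vector $w$ for which the same quantities are positive. Then $P_w(u)=\sum_{\alpha\in\mathcal F_0}c_\alpha u^\alpha$. Let $a_i=e^{-b_i}\lim\sgn x_i$. We have $\rho_\alpha=a^{\alpha-\alpha_0}$ on $\mathcal F_0$, and hence $Q(1,\dots,1)=a^{-\alpha_0}P_w(a)\ne0$.

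There is a limit of the form \eqref{lim} for $g$ too, with some exponent $\beta_0$ and some non-zero polynomial. We use $|g|\le|P|$ at a real $u$ where this polynomial does not vanish. This gives $|x^{\beta_0}|\le C|x^{\alpha_0}|$ on a set of $\UU$. On a smaller set of $\UU$ we therefore have
$$\sup_{|u_i|\le2}|g(x_1u_1,\dots,x_Du_D)|\le C|x^{\beta_0}|\le C|x^{\alpha_0}|\le C|P(x)|.$$
Thus some $Y(x,C)$ belongs to $\UU$. This contradiction proves \eqref{box}.

\medskip
{\bf Step II}. We prove i). By Cramer's rule,
$$(A+s)^{-1}=\frac{\sum_{j=0}^{n-1}s^{n-1-j}\Theta_j}{\sum_{j=0}^ns^{n-j}e_j},$$
where the matrices $\Theta_j$ are analytic. At a real point, $\Theta_j$ acts on the $i$-th eigenvector of $A$ as the $j$-th symmetric function of the other $n-1$ eigenvalues. Hence
$$\|\Theta_j\|\le e_j,\qquad\|T\Theta_j\|^2\le\|A^{\half}\Theta_j\|^2\le e_je_{j+1}.$$
We apply Step I with $P=e_j$ to $e_j$ itself and to the entries of $\Theta_j$. We apply it with $P=e_je_{j+1}$ to the squares of the entries of $T\Theta_j$. Since \eqref{box} persists when $\LL$ is enlarged, one set $\LL$ serves for all these functions.

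For regular $\xi$ and $|\arg s|\le3\pi/4$ we have $|\det(A(\xi)+s)|\ge c\sum_j|s|^{n-j}e_j(\xi)$. By \eqref{box} and the Schwarz lemma,
$$|e_j(\xi+\zeta)-e_j(\xi)|\le C|\zeta|_\xi\,e_j(\xi).$$
So there is a fixed $c_0>0$ such that the lower bound for the determinant persists at $\xi+\zeta$ when $|\zeta|_\xi<c_0$. At these points,
\begin{equation}\label{res}
\|(A+s)^{-1}\|\le\frac C{|s|},\qquad\|T(A+s)^{-1}\|\le C\sum_j\frac{\sqrt{\mu_j}}{|s|+\mu_j}\le\frac C{\sqrt{|s|}}.
\end{equation}
Here $\mu_j=e_{j+1}(\xi)/e_j(\xi)$, and the sum runs over those $j$ for which $e_{j+1}(\xi)\ne0$. We insert \eqref{res} in the formulas
\begin{equation}\label{calc}
\begin{aligned}
(A+\eps)^{-\half}&=\frac1\pi\int_0^\infty(A+\eps+s)^{-1}\frac{ds}{\sqrt s},\\
e^{-tA}&=\frac1{2\pi i}\int e^{ts}(A+s)^{-1}ds,
\end{aligned}
\end{equation}
where the last contour is the boundary of $\{|\arg s|\le3\pi/4,\ |s|\ge1/t\}$. Since $\int_0^\infty\frac{\sqrt\mu}{s+\mu}\frac{ds}{\sqrt s}=\pi$, the three families have uniformly bounded holomorphic extensions to $|\zeta|_\xi<c_0$. Lemma \ref{marc} gives i).

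\medskip
{\bf Step III}. Let $P_1,\dots,P_m$ be real-analytic and not identically zero, and assume that one of them is degenerate. We show that there are linear maps $B_\nu\to0$, points $\xi_\nu(\sigma)\to0$, real numbers $c_{j,\nu}$, and integers $k_j\ge0$ which are not all zero, such that
\begin{equation}\label{blow}
c_{j,\nu}P_j(\xi_\nu(\sigma)+B_\nu y)\longrightarrow(y_2-\sigma y_1)^{k_j},\qquad1\le j\le m,
\end{equation}
locally uniformly in $(\sigma,y)\in\R\times\R^2$.

Choose coordinates, weights $w$ and $a\in(\R\setminus\{0\})^D$ such that one of the polynomials $Q_j=(P_j)_w$ vanishes at $a$. This forces $D\ge2$. That polynomial vanishes on the whole curve $\Gamma(s)=(a_is^{w_i})_i$. The $w_i$ are distinct and positive. A Vandermonde determinant therefore shows that $\Gamma'(s),\dots,\Gamma^{(D)}(s)$ form a basis for every $s>0$.

Given a non-zero polynomial $R(s,x)$ on $\R\times\R^D$ and a polynomial curve $\eta$, we write
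\begin{equation}\label{cone}
R(s,\eta(s)+\tau x)=\tau^k\widetilde R(s,x)+O(\tau^{k+1}),\qquad\widetilde R\not\equiv0,
\end{equation}
and call $\widetilde R$ the tangent cone of $R$ along $\eta$. It is homogeneous of degree $k$ in $x$. We have $k>0$ exactly when $R(s,\eta(s))\equiv0$.

Let $R_j^1$ be the tangent cone of $Q_j$ along $\Gamma$. The function $Q_j(\Gamma(s)+\tau x)$ is annihilated by $\tau\partial_s-\Gamma'(s)\cdot\nabla_x$. Taking the lowest power of $\tau$, we find $\Gamma'(s)\cdot\nabla_xR_j^1=0$. So the following property holds for $r=1$.
\begin{quote}
The polynomials $R_j^r(s,\cdot)$ are homogeneous, not all of degree zero, and invariant under translations in the directions $\Gamma'(s),\dots,\Gamma^{(r)}(s)$.
\end{quote}
This property implies $r<D$. If none of the polynomials $R_j^r(s,\Gamma^{(r+1)}(s))$ vanishes identically, we stop.

Otherwise, let $R_j^{r+1}$ be the tangent cone of $R_j^r$ along $\eta=\Gamma^{(r+1)}$. One of these cones has positive degree, and all of them inherit the previous invariances. By Euler's identity, $R_j^r(s,\eta(s)+\tau x)$ is annihilated by
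$$\eta(s)\cdot\nabla_x+\tau\,(x\cdot\nabla_x-\deg_xR_j^r).$$
Hence $R_j^{r+1}(s,\cdot)$ is also invariant in the direction $\eta(s)$, and the property holds for $r+1$.

The process thus stops at some $r<D$. Choose $s_0>0$ such that all the numbers $b_j=R_j^r(s_0,\Gamma^{(r+1)}(s_0))$ are non-zero, and let $k_j=\deg_xR_j^r$. For $s=s_0+\eps\sigma$, invariance in the direction $\Gamma^{(r)}(s)$ gives
\begin{align*}
&R_j^r\Big(s,\ \frac{y_1}\eps\Gamma^{(r)}(s_0)+y_2\Gamma^{(r+1)}(s_0)\Big)\\
&\qquad=R_j^r\Big(s,\ y_1\frac{\Gamma^{(r)}(s_0)-\Gamma^{(r)}(s)}\eps+y_2\Gamma^{(r+1)}(s_0)\Big)\longrightarrow b_j(y_2-\sigma y_1)^{k_j}
\end{align*}
as $\eps\to0$.

Each of the passages $P_j\to Q_j\to R_j^1\to\dots\to R_j^r$ is a locally uniform limit of rescalings. In these rescalings the changes of variables do not depend on $j$, and only the translations depend on $s$. We choose $\eps$ first, then the parameters $\tau$ in reverse order, and last the parameter $z$ in $Q_j(x)=\lim_{z\to0}z^{-\kappa_j}P_j((z^{w_i}x_i)_i)$. Taking each of them small enough yields \eqref{blow}.

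\medskip
{\bf Step IV}. We prove ii). Suppose that $A$ is degenerate. Apply Step III to $e_1,\dots,e_m$, where $m$ is the generic rank of $A$. Put $c_{0,\nu}=1$ and $k_0=0$. Since $e_j\ge0$, the $k_j$ are even and $c_{j,\nu}>0$ for large $\nu$. All functions below are evaluated at $\xi_\nu(\sigma)+B_\nu y$, where $u=y_2-\sigma y_1\ne0$.

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $A$. Then $e_j\asymp\lambda_1\cdots\lambda_j$, and so $\lambda_j\asymp e_j/e_{j-1}$, with constants depending only on $n$. Let $i$ be the first index with $k_i>0$, and set $t_\nu=c_{i,\nu}/c_{i-1,\nu}$. We have
\begin{equation}\label{li}
t_\nu\lambda_i\asymp t_\nu e_i/e_{i-1}\longrightarrow u^{k_i}.
\end{equation}
If $i>1$, then for large $\nu$ we also have $t_\nu\lambda_{i-1}\asymp t_\nu c_{i-2,\nu}/c_{i-1,\nu}$. The right-hand side does not depend on $u$. As $\lambda_{i-1}\ge\lambda_i$ and $u$ can be arbitrarily large in \eqref{li}, it follows that $t_\nu\lambda_{i-1}\to\infty$.

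Consequently, for $1\le r\le m-i+1$, the $r$-th symmetric function of $t_\nu\lambda_i,\dots,t_\nu\lambda_m$ equals
$$t_\nu^r\frac{e_{i-1+r}}{e_{i-1}}+o(1)=\frac{t_\nu^rc_{i-1,\nu}}{c_{i-1+r,\nu}}\,u^{k_{i-1+r}}(1+o(1))+o(1).$$
Taking $u=1$, we see that the coefficients on the right are bounded. We pass to a subsequence along which they converge. Then, for $i\le j\le m$, the numbers $t_\nu\lambda_j$ converge to continuous functions $\mu_j(u)$ of $u\ne0$ alone. The largest of them is $\mu_i(u)\asymp u^{k_i}$. Therefore
$$\tr F(t_\nu A)\longrightarrow\phi(u):=(i-1)F(\infty)+\sum_{j=i}^mF(\mu_j(u)).$$
The last sum is positive for $u\ne0$ and tends to $0$ as $u\to0$. So $\phi$ is not a.e.\ constant, which contradicts Lemma \ref{besi}.
\end{proof}

\section{Boundedness of Riesz transforms on abelian coverings}

We now come to the main theorem. The condition $(\Top_{-1})$ is understood to be empty.

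\begin{theorem}\label{main}
Let $M$ be a connected Riemannian covering of a closed manifold $N$ with deck group $\Z^D$. Let $k\ge0$ and $p\in(1,\infty)$, $p\ne2$. The following assertions are equivalent.

i) $\sup_{\eps>0}\|d(\Delta_k+\eps)^{-\half}\|_{p\to p}<\infty$.

ii) $\sup_{t>0}\sqrt t\,\|de^{-t\Delta_k}\|_{p\to p}<\infty$.

iii) The condition $(\Top_k)$ holds.

\noindent Moreover, $\sup_{t>0}\|e^{-t\Delta_k}\|_{p\to p}<\infty$ if and only if $(\Top_{k-1})$ and $(\Top_k)$ both hold.
\end{theorem}

\begin{remark}\label{rem}
Under $(\Top_k)$, the operator $d\Delta_k^{-\half}$ and its adjoint $d^*\Delta_{k+1}^{-\half}$ are therefore bounded on $L^p$ for all $p\in(1,\infty)$. The condition is a homotopy invariant of the covering. It always holds if $D=1$. It also holds for $k=0$, since $H_0(N;\Lambda_\Gamma)$ is $\C[[z]]/(z^{w_1})$ for $\xi_0\in2\pi\Z^D$ and is zero otherwise. Finally, $(\Top_1)$ depends only on $\pi_1(N)\to\Z^D$, because $H_1(N;\Lambda_\Gamma)=H_1(\pi_1(N);\Lambda_\Gamma)$.
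\end{remark}

The proof needs two lemmas. The first one rests on the Floquet decomposition, for which we refer to \cite{L}. Choose a smooth map $h:M\to\R^D$ with $h(\gamma x)=h(x)+\gamma$. The form $\alpha_\xi=d(\xi\cdot h)$ descends to $N$. On $N$ we put
$$d_\xi=d+i\alpha_\xi\wedge,\qquad\Delta(\xi)=d_\xi d_\xi^*+d_\xi^*d_\xi.$$
Let $\Omega$ be a bounded fundamental domain. We identify $L^p(\Omega)$ with $L^p(N)$, and $L^p(M)$ with $\ell^p(\Z^D;L^p(\Omega))$, omitting the bundles from the notation. Under Fourier series on $\Z^D$, the operators $d$ and $\Delta_k$ have the symbols $d_\xi$ and $\Delta(\xi)$, conjugated by $e^{i\xi\cdot h}$.

Fix $\xi_0$. For $\xi$ near $\xi_0$, let $\Pi_\xi$ be the Riesz projection of $\Delta(\xi)$ for a small circle around $0$ which encloses no non-zero eigenvalue of $\Delta(\xi_0)$. It is holomorphic in $\xi$ and commutes with $d_\xi$. Its range is a finite-dimensional graded space $E_\xi=\bigoplus_kE_\xi^k$ of smooth forms. For real $\xi$ we choose real-analytic orthonormal bases, and denote by $T_k(\xi)$ the matrix of $d_\xi:E_\xi^k\to E_\xi^{k+1}$. Then $T_k(\xi_0)=0$ and $T_kT_{k-1}=0$. The matrix of $\Delta(\xi)$ on $E_\xi^k$ is
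$$A_k=T_k^*T_k+T_{k-1}T_{k-1}^*.$$

\begin{lemma}\label{floquet}
Let $(S_t)$ be one of the three families in \eqref{R}--\eqref{H}, or the single operator $d\Delta_k^{-\half}$. Let $s_t$ be the matrix obtained on replacing $d$ by $T_k$ and $\Delta_k$ by $A_k$. Then $\sup_t\|S_t\|_{p\to p}<\infty$ if and only if $(s_t)$ is bounded in $\Mp$ near $\xi_0$ for every $\xi_0$.
\end{lemma}

\begin{proof}
A periodic operator-valued symbol of class $C^{D+1}$ has summable Fourier coefficients. It therefore defines a bounded operator on the corresponding $\ell^p$ spaces. We also recall that for scalar symbols supported in a fixed small ball, the $\Mp$ norm is equivalent to the multiplier norm on $\ell^p(\Z^D)$, see \cite{J}.

Let $S_t(\xi)$ be obtained from $S_t$ by substituting $d_\xi$ and $\Delta(\xi)$. Let $\chi$ be a real cut-off function with small support around $\xi_0$. The chosen bases, multiplied by $\chi e^{i\xi\cdot h}$, form the symbol of an operator $J$ from $\C^n$-valued sequences to forms on $M$, where $n=\dim E_\xi$. Both $J$ and $J^*$ are bounded for every $p$. The symbol of $J^*S_tJ$ is $\chi^2s_t$, which proves that the condition is necessary.

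Conversely, composing the multiplier $\chi s_t$ with $J$ and $J^*$ gives the operator associated with $\chi^3S_t(\xi)\Pi_\xi$. By a partition of unity, it remains to treat $\chi^3S_t(\xi)(I-\Pi_\xi)$. It is enough to show that $S_t(\xi)(I-\Pi_\xi)$ extends holomorphically to a fixed complex neighbourhood of $\xi_0$, with uniformly bounded norm on $L^p(N)$.

In this expression we can replace $\Delta(\xi)$ by $L_\xi=\Delta(\xi)+\Pi_\xi$. The operator $L_{\xi_0}$ is elliptic, positive and invertible on a closed manifold. By elliptic theory (see \cite{Se}), the operators $(L_{\xi_0}+\eps)^{-\half}$, $\eps\ge0$, are uniformly bounded from $L^p$ to $W^{1,p}$, and
$$\|(L_{\xi_0}+s)^{-1}\|_{L^p\to W^{j,p}}\le C(1+|s|)^{\frac j2-1},\qquad j=0,1,\quad|\arg s|\le\tfrac{3\pi}4.$$
We have $\|L_\xi-L_{\xi_0}\|_{W^{1,p}\to L^p}\le C|\xi-\xi_0|$. A Neumann series gives the same resolvent bounds for complex $\xi$ near $\xi_0$. The resolvent identity then yields
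$$\|(L_\xi+s)^{-1}-(L_{\xi_0}+s)^{-1}\|_{L^p\to W^{1,p}}\le C(1+|s|)^{-1}.$$
The required bounds now follow from the formulas \eqref{calc}.
\end{proof}

Next we triangulate $N$ and lift the triangulation to $M$. The cochains $\varphi$ on $M$ with $\varphi(\gamma\,\cdot)=e^{i\xi\cdot\gamma}\varphi$ form a finite-dimensional complex. Its differentials $\delta_k(\xi)$ are matrices of trigonometric polynomials. The transposes of the matrices $\delta_k(\Gamma(z))$ compute $H_*(N;\Lambda_\Gamma)$. Thus the torsion submodule of $H_k(N;\Lambda_\Gamma)$ is
\begin{equation}\label{tors}
\bigoplus_i\C[[z]]/(z^{n_i}),\qquad1\le n_1\le n_2\le\cdots,
\end{equation}
where the $z^{n_i}$ are the non-zero, non-invertible entries in the Smith normal form of $\delta_k(\Gamma(z))$.

\begin{lemma}\label{derham}
Let $(\C^{m_k},K_k(\xi))_k$ be a family of cochain complexes, real-analytic near $\xi_0$, with $K_k(\xi_0)=0$ for all $k$. Assume that there is a real-analytic family of chain maps from it to the smooth forms on $N$ with differential $d_\xi$, which induces an isomorphism in cohomology at $\xi_0$. Then, near $\xi_0$,
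$$\delta_k(\xi)=G(\xi)\,\big(K_k(\xi)\oplus I\oplus0\big)\,G'(\xi),$$
where $G$ and $G'$ are analytic and invertible, and $I$ and $0$ are blocks of fixed sizes.
\end{lemma}

\begin{proof}
Integrating $e^{i\xi\cdot h}\omega$ over simplices defines a chain map from forms to cochains. By de Rham's theorem for flat bundles, it induces an isomorphism in cohomology. Compose it with the given maps. The result is injective at $\xi_0$, because $K_k(\xi_0)=0$, and hence it is injective near $\xi_0$.

The quotient complex is analytic in $\xi$ and acyclic at $\xi_0$. Its Laplacian is therefore invertible near $\xi_0$. So its differential $\bar\delta$ has constant rank, and there is an analytic $\kappa$ with $\bar\delta\kappa+\kappa\bar\delta=I$. If $\iota$ is an analytic linear section of the quotient map, then $\delta\iota\kappa+\iota\kappa\bar\delta$ is a section which is also a chain map. The cochain complex thus splits analytically into the given complex and the quotient.
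\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{derham} applies to $K_k=T_k$, by the Hodge theorem. Let $\Gamma$ be a curve \eqref{curve}. Since $T_k(\xi_0)=0$, the non-zero entries of the Smith form of $T_k(\Gamma(z))$ are exactly the $z^{n_i}$ in \eqref{tors}. By the Cauchy-Binet formula, $e_j(T_k^*T_k)$ is the sum of the squared moduli of the $j\times j$ minors of $T_k$. Its order of vanishing along $\Gamma$ is therefore $2(n_1+\dots+n_j)$, and is infinite if there are fewer than $j$ exponents. These orders determine the module \eqref{tors}, and are determined by it. Hence
$$(\Top_k)\iff T_k^*T_k\text{ is non-degenerate at $\xi_0$ for every }\xi_0.$$

Note that $T_kF(A_k)=T_kF(T_k^*T_k)$ for every function $F$. So iii) implies i) and ii), by Theorem \ref{matrix} i) and Lemma \ref{floquet}.

Conversely, assume i) or ii). Then the matrices $s_t$ of Lemma \ref{floquet} are bounded in $\Mp$ near each $\xi_0$, and so are the functions $\tr(s_t^*s_t)$. These functions are $\tr F(tT_k^*T_k)$. In the first case $F(\lambda)=\lambda/(1+\lambda)$ and $t=1/\eps$. In the second case $F(\lambda)=\lambda e^{-2\lambda}$. Theorem \ref{matrix} ii) gives iii).

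We turn to the last statement. The matrices $T_{k-1}T_{k-1}^*$ and $T_{k-1}^*T_{k-1}$ have the same non-zero eigenvalues, and
$$e^{-tA_k}=e^{-tT_k^*T_k}e^{-tT_{k-1}T_{k-1}^*}.$$
So $(\Top_{k-1})$ and $(\Top_k)$ imply \eqref{H}. If \eqref{H} holds, then $A_k$ is non-degenerate, by Theorem \ref{matrix} ii) with $F(\lambda)=1-e^{-\lambda}$. Let $T$ be $T_k$ or $T_{k-1}^*$. By Theorem \ref{matrix} i), the family $T(A_k+\eps)^{-\half}=T(T^*T+\eps)^{-\half}$ is bounded in $\Mp$ near $\xi_0$. As above, this implies that $T^*T$ is non-degenerate.
\end{proof}

\section{Riesz transforms on coverings of K\"ahler manifolds}\label{sec:kahler}

\begin{theorem}\label{kahler}
Let $N$ be a closed Riemannian manifold which is homotopy equivalent to a compact K\"ahler manifold. Let $M$ be a connected covering of $N$ with deck group $\Z^D$. Then for every $k$ and every $p\in(1,\infty)$:

i) the estimates \eqref{R}, \eqref{G} and \eqref{H} hold;

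ii) the Riesz transforms $d\Delta_k^{-\half}$ and $d^*\Delta_k^{-\half}$ are bounded on $L^p$;

iii) the three projections of the $L^2$ Hodge decomposition are bounded on $L^p$.
\end{theorem}

\begin{proof}
The projections onto the closures of the exact and of the coexact forms are products of two Riesz transforms. By Theorem \ref{main} and Remark \ref{rem}, it is therefore enough to prove $(\Top_k)$ for all $k$. For this we may assume that $N$ is K\"ahler, and choose $h$ so that the forms $\alpha_\xi$ are harmonic.

\medskip
{\bf Step I}. We show that for each $\xi_0$, Lemma \ref{derham} applies to a complex whose differential at $\xi_0+v$ is linear in $v$. This is the phenomenon discovered in \cite{GL}. We include a proof in the form needed here.

Let $\nabla=d_{\xi_0}$, which is a flat unitary connection. Let $\Pi$ be the projection onto the space $\mathcal H$ of its harmonic forms, and let $H=\nabla^*\Delta(\xi_0)^{-1}(I-\Pi)$. Then
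$$\nabla H+H\nabla=I-\Pi,\qquad H^2=H\Pi=\Pi H=0.$$
For small $v$ put $\beta=i\alpha_v\wedge$, and define $J_v\eta=(I+H\beta)^{-1}\eta$ for $\eta\in\mathcal H$. Since $H$ gains one derivative, $J_v\eta$ is smooth, and it is analytic in $v$ in every Sobolev norm.

Let $\omega=J_v\eta$ and $\theta=(\nabla+\beta)\omega$. From $\omega=\eta-H\beta\omega$ we get $H\omega=0$ and $\Pi\omega=\eta$. Hence $H\theta=\omega-\eta+H\beta\omega=0$. Applying $H$ to $(\nabla+\beta)\theta=0$ then gives $\theta+H\beta\theta=\Pi\theta$. Since $\Pi\theta=\Pi\beta\omega$, this says that
$$d_{\xi_0+v}J_v\eta=J_v\Pi\beta\omega.$$

Now let $\nabla^c=i(\nabla^{0,1}-\nabla^{1,0})$. By the K\"ahler identities, $\nabla^c$ anticommutes with $H$, and $\ker\nabla^c=\mathcal H\oplus\im\nabla^c$ orthogonally. It also anticommutes with $\beta$, because $\alpha_v$ is harmonic. It follows that $\omega$ and $\beta\omega$ lie in $\ker\nabla^c$. Then $H\beta\omega$ and $\beta H\beta\omega$ lie in $\im\nabla^c$, and so $\Pi\beta\omega=\Pi\beta\eta$.

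Thus $J_v$ is an injective chain map from $\mathcal H$, equipped with the differential $K(v)=i\Pi(\alpha_v\wedge\cdot)$. For $v=0$ it is the inclusion of the harmonic forms. By Lemma \ref{derham}, $\delta_k(\xi_0+v)$ is analytically equivalent to $K_k(v)\oplus I\oplus0$ for $v$ in a neighbourhood $U$ of $0$.

\medskip
{\bf Step II}. We prove the following statement by induction on $r$. For any $\xi_0,v_1,\dots,v_r\in\R^D$ and any integers $0<w_1<\dots<w_r$, the Smith form of $\delta_k(\xi_0+\sum_ia_iz^{w_i}v_i)$ does not depend on $a\in(\R\setminus\{0\})^r$.

There is nothing to prove for $r=0$. For $r\ge1$, fix $\tau>0$ with $\tau v_1\in U$. By linearity,
$$K_k\Big(\sum_{i=1}^ra_iz^{w_i}v_i\Big)=\frac{a_1}\tau z^{w_1}K_k\Big(\tau v_1+\sum_{i=2}^r\frac{\tau a_i}{a_1}z^{w_i-w_1}v_i\Big).$$
After adding the fixed blocks $I$ and $0$, the last matrix is equivalent to $\delta_k$ along a curve with $r-1$ terms based at $\xi_0+\tau v_1$. By the induction hypothesis its Smith form does not depend on $a$. The same then holds for the left-hand side, and Step I completes the induction. The case $r=D$ gives $(\Top_k)$.
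\end{proof}

\section{Negative results for the Riesz transform on $1$-forms}

For a matrix $T$, we call $\lim_{\eps\to0}T(T^*T+\eps)^{-\half}$ its \emph{polar part}. Both proofs in this section end with the same observation. Suppose that $T=fS$ has rank at most one, where $f$ is as in Corollary \ref{feff}, $S$ is analytic and $S(\xi_0)\ne0$. Then the polar part of $T$ is $(\sgn f)S/|S|$, where $|S|$ is the Hilbert-Schmidt norm. Some entry of the analytic matrix $S/|S|$ does not vanish at $\xi_0$. Hence this polar part is not in $\Mp$ near $\xi_0$ when $p\ne2$.

\begin{theorem}\label{periodic}
Let $N$ be a closed Riemannian manifold with fundamental group
$$\big\langle a,b,c\ \big|\ aba^{-1}b^{-1},\ \ (aca^{-1})(a^{-1}ca)(bcb^{-1})(b^{-1}cb)c^{-1}\big\rangle.$$
Let $M$ be the $\Z^2$-covering defined by $a\mapsto(1,0)$, $b\mapsto(0,1)$, $c\mapsto0$. Then for every $p\ne2$, the Riesz transform $d\Delta_1^{-\half}$ is unbounded on $L^p$, and $\sup_t\|e^{-t\Delta_1}\|_{p\to p}=\infty$.
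\end{theorem}

Such manifolds exist in every dimension at least $4$, since the group is finitely presented.

\begin{proof}
We compute in the twisted chain complex of the presentation. The boundaries of $a$, $b$ and $c$ are $e^{i\xi_1}-1$, $e^{i\xi_2}-1$ and $0$. The boundaries of the two relations are $(1-e^{i\xi_2})a+(e^{i\xi_1}-1)b$ and $f(\xi)c$, where
$$f(\xi)=2\cos\xi_1+2\cos\xi_2-1.$$
The function $f$ has a simple zero along a curve through $\xi_0=(2\pi/3,0)$, with non-zero curvature there.

Near $\xi_0$ the twisted $H_0$ vanishes. The twisted $H_1$ has dimension $1$ on this curve and vanishes elsewhere. Thus $E^0_\xi=0$ and $\dim E^1_\xi=1$, and $T_1$ is a column vector which vanishes exactly on $\{f=0\}$. Along a line $\Gamma$ crossing the curve transversally at $\xi_0$, we have $H_1(N;\Lambda_\Gamma)=\C[[z]]/(z)$. By Lemma \ref{derham}, $T_1$ vanishes to order one along $\Gamma$. Hence $T_1=fS$ with $S$ analytic and $S(\xi_0)\ne0$.

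The observation above and Lemma \ref{floquet} show that $d\Delta_1^{-\half}$ is unbounded. In particular $(\Top_1)$ fails, and Theorem \ref{main} gives the assertion on the semigroup.
\end{proof}

\begin{remark}\label{square}
Replace the second relation by a product of conjugates of $c^{\pm1}$ whose boundary is $f^2c$. Near each zero of $f$ we now have $T_1=f^2S$ with $S\neq0$, and its polar part is a.e.\ equal to an analytic function. At all other points the twisted $H_1$ is that of the torus, so $T_1^*T_1$ is non-degenerate there. By Theorem \ref{matrix} and Lemma \ref{floquet}, $d\Delta_1^{-\half}$ is bounded on every $L^p$. However, $f$ is degenerate at $(2\pi/3,0)$, and so \eqref{R} fails for $k=1$ and all $p\ne2$.
\end{remark}

\begin{theorem}\label{nil}
Let $G$ be the simply connected nilpotent Lie group whose Lie algebra $\mathfrak g$ has basis $X_0,X_1,Y_0,Y_1,Z_0,Z_1,Z_2$ and non-zero brackets
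$$[X_i,Y_j]=Z_{i+j},\qquad i,j\in\{0,1\}.$$
For every left-invariant Riemannian metric on $G$ and every $p\ne2$, the Riesz transform $d\Delta_1^{-\half}$ is unbounded on $L^p$, and $\sup_t\|e^{-t\Delta_1}\|_{p\to p}=\infty$.
\end{theorem}

\begin{proof}
Let $d_0$ be the exterior derivative on left-invariant forms. Its kernel $V\subset\mathfrak g^*$ is spanned by the forms $x_i,y_j$ dual to $X_i,Y_j$. The space $W=d_0\mathfrak g^*$ is spanned by
$$x_0\wedge y_0,\qquad x_0\wedge y_1+x_1\wedge y_0,\qquad x_1\wedge y_1.$$
For $\xi\in V\simeq\R^4$, let $T(\xi)$ be the restriction of $d_\xi=d_0+i\xi\wedge$ to complex left-invariant $1$-forms. Let $U(\xi)$ be its polar part. If $\xi\ne0$ and $T(\xi)\omega=0$, then $\xi\wedge\omega\in\Lambda^2V_\C$. This forces $\omega\in V_\C$, and then $\omega\in\C\xi$. Thus $\ker T(\xi)=\C\xi$.

Suppose that one of the two assertions of the theorem fails.

\medskip
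{\bf Step I}. We prove that $U$ is in $\Mp$ near $0$. Use exponential coordinates $G=\R^4\times\R^3$, and trivialize forms by left translation. Then $d+d^*=\mathcal D_0+\mathcal D'$. Here $\mathcal D_0$ is the constant coefficient operator in the first four variables with symbol $d_\xi+d_\xi^*$. Each term of $\mathcal D'$ is a derivative in a central variable, with a coefficient depending only on the first four variables.

Dilating the central variables conjugates $d+d^*$ to $\mathcal D_\tau=\mathcal D_0+\tau\mathcal D'$, and this preserves operator norms on $L^p$. As $\tau\to0$, we have $\mathcal D_\tau\to\mathcal D_0$ on the common core $C_c^\infty$, and hence in the strong resolvent sense. So $e^{-t\mathcal D_\tau^2}\to e^{-t\mathcal D_0^2}$ strongly on $L^2$. Also $\sgn\mathcal D_\tau\to\sgn\mathcal D_0$ strongly on $(\ker\mathcal D_0)^\perp$. This subspace contains all $1$-forms, because $\ker T(\xi)=\C\xi$.

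The Riesz transform is the component of $\sgn(d+d^*)$ from degree $1$ to degree $2$. If it is bounded on $L^p$, then Fatou's lemma gives $U\in\Mp$. If instead the semigroup is uniformly bounded, then $e^{-tA}$ is bounded in $\Mp$, where $A(\xi)$ is $(d_\xi+d_\xi^*)^2$ in degree $1$. We apply part ii) and then part i) of Theorem \ref{matrix}, and let $\eps\to0$. This shows again that $U$ is in $\Mp$ near $0$.

\medskip
{\bf Step II}. We pass to low frequencies. Let $\Pi_0$ and $\Pi_0'$ be the orthogonal projections onto $V$ and $W^\perp$, and put $K(\xi)=\Pi_0'(\xi\wedge\cdot)\Pi_0$. Write elements of $V$ as $\xi=(a,b)=\sum a_ix_i+\sum b_jy_j$, and set $[a,b]=a_0b_1-a_1b_0$. In the basis $x_0\wedge x_1$, $y_0\wedge y_1$, $x_0\wedge y_1$ of $\Lambda^2V/W$, the map $K(\xi)$ is
\begin{equation}\label{cup}
(a',b')\longmapsto\big([a,a'],\ [b,b'],\ [a,b']-[a',b]\big).
\end{equation}
It has rank $3$ wherever $f(\xi):=[a,b]$ is non-zero.

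Fix such a $\xi$. Let $\Pi_\eps$ and $\Pi_\eps'$ be the spectral projections of $T^*T(\eps\xi)$ and $TT^*(\eps\xi)$ for the eigenvalues which tend to $0$ with $\eps$. They differ from $\Pi_0$ and $\Pi_0'$ by $O(\eps)$. Since $d_0\Pi_0=0$ and $\Pi_0'd_0=0$, we have $\Pi_\eps'd_0\Pi_\eps=O(\eps^2)$. Therefore
$$\eps^{-1}T(\eps\xi)\Pi_\eps=\eps^{-1}\Pi_\eps'T(\eps\xi)\Pi_\eps\longrightarrow iK(\xi)\qquad(\eps\downarrow0).$$
All these matrices have rank $3$, so their polar parts converge. Thus $U(\eps\xi)\Pi_0$ tends a.e.\ to the polar part of $iK(\xi)$. By Step I and dilation invariance, the polar part of $K$ belongs to $\Mp$.

\medskip
{\bf Step III}. We work near the point $\xi_0$ given by $a=b=(1,0)$. The first two linear forms in \eqref{cup} are independent there. Their common kernel is spanned by $(a,0)$ and $(0,b)$, on which the third form takes the values $-f$ and $f$. So $K$ has two singular values bounded away from $0$, one comparable to $|f|$, and no other non-zero ones.

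Let $\Pi$ be the analytic spectral projection of $K^*K$ which removes the two large eigenvalues. Then $K\Pi=fS$ has rank at most one, with $S$ analytic and $S(\xi_0)\ne0$. Its polar part is the polar part of $K$ multiplied by $\Pi$, and so it lies in $\Mp$ near $\xi_0$. On the plane $a=(1,s)$, $b=(1+s,s+r)$ we have $f=r-s^2$. This contradicts the observation at the beginning of the section.
\end{proof}

\begin{remark}
The manifolds in Theorems \ref{periodic} and \ref{nil} have bounded geometry and satisfy doubling and Li-Yau estimates. Their Riesz transforms on functions are bounded on every $L^p$ by \cite{Du} and \cite{A}. By \cite{AMR}, $e^{-t\Delta_1}$ is uniformly bounded on the Hardy spaces $H^p$ of $1$-forms. Hence $H^p\ne L^p$ for every $p\ne2$ on these manifolds. The identification made in \cite{CMO} therefore fails without the subcritical condition, on any interval of exponents.
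\end{remark}

\end{document}
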